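# Near coherence of filters with large continuum, and the character spectrum of βω

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a proper ℵ₂-c.c. forcing that adds any prescribed regular uncountable number of Miller-like reals, while an ultrafilter generated by ground-model sets exists in the extension. We use it to show that Near Coherence of Filters is consistent with 𝔲 = ℵ₁ and with 𝔡 and 𝔠 arbitrarily large. The same forcing makes a prescribed set of cardinals, subject to two closure conditions, the exact set of characters of ultrafilters on ω. No large cardinals are used. We also show that the regular part of this set obeys a restriction in ZFC.

## 1. Introduction

Ultrafilters on ω are always nonprincipal. The *character* χ(U) is the least size of a base of U, and Sp is the set of all characters. Its minimum is 𝔲 and its maximum is 𝔠. Each of its members has uncountable cofinality [7, Proposition 1.4].

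**The spectrum.** Brendle and Shelah [7] showed that Sp can be large and asked whether it can have gaps. Shelah [12] obtained a gap from measurable cardinals. He asked whether ℵ₁, ℵ₃ ∈ Sp implies ℵ₂ ∈ Sp, and whether there are any restrictions on Sp ∩ Reg. In [13] he kept prescribed formerly measurable cardinals out of Sp. From infinitely many compact cardinals, he also prescribed Sp ∩ ℵ_ω.

**Near coherence.** Ultrafilters U and W are *nearly coherent* if f(U) = f(W) for some finite-to-one f. This is an equivalence relation. Blass's principle NCF says that it has only one class. NCF implies that 𝔲 < 𝔡, that 𝔡 is regular, and that there are no Q-points [2].

Blass and Shelah proved NCF consistent [4, 5]; see also [11]. These models are countable support iterations, and they satisfy 𝔠 = ℵ₂. There are c.c.c. models with a large gap between 𝔲 and 𝔡 [6], but NCF fails in them [10]. To my knowledge, no model of NCF with 𝔠 > ℵ₂ was known.

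Call a set S of cardinals *admissible* if:

- **(S1)** its members have uncountable cofinality, ℵ₁ ∈ S, and S has a maximum;
- **(S2)** ν⁺ ∈ S whenever ν is a limit point of S of cofinality ω;
- **(S3)** S contains its singular limit points of uncountable cofinality.

**Main Theorem.** *Assume GCH. Let S be admissible, with maximum λ. Let δ be a regular uncountable cardinal such that S contains every cardinal ≤ δ of uncountable cofinality. Then there is a proper ℵ₂-c.c. forcing, hence one preserving cofinalities, that forces*

$$\mathrm{Sp}=S,\qquad \mathfrak u=\aleph_1,\qquad \mathfrak d=\delta,\qquad \mathfrak c=\lambda .$$

*If δ ≥ ℵ₂, it also forces NCF.*

Taking S to be the set of all cardinals ≤ λ of uncountable cofinality gives the first corollary.

**Corollary A.** *Assume GCH. Let δ ≥ ℵ₂ be regular and let λ ≥ δ have uncountable cofinality. In a cofinality-preserving extension, NCF holds, 𝔲 = ℵ₁, 𝔡 = δ and 𝔠 = λ.*

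The conditions on δ and λ are necessary. In particular, NCF implies neither 𝔡 = 𝔲⁺ nor 𝔡 = 𝔠.

With δ = ℵ₁, every admissible set is a spectrum. Examples are {ℵ₁, ℵ₃} and {ℵ₁} ∪ {ℵ_p : p prime} ∪ {ℵ_{ω+1}}. For regular cardinals we get a characterization.

**Corollary B.** *Assume GCH, and let C be a set of regular uncountable cardinals. The following are equivalent.*

1. *Some proper cofinality-preserving forcing forces 𝔲 = 𝔡 = ℵ₁ and Sp ∩ Reg = C.*
2. *ℵ₁ ∈ C, and ν⁺ ∈ C for every limit point ν of C of cofinality ω.*

Finally, Shelah's question about restrictions has a positive answer outright.

**Theorem C (ZFC).** *Sp ∩ Reg ≠ {ℵₙ : 1 ≤ n < ω}.*

All our models have 𝔲 = ℵ₁, and we do not claim that (S3) is necessary.

**Method.** The forcing has δ coordinates called *clocks*. At each stage an initial segment of the clocks moves, and a clock may wait arbitrarily long while the lower ones run. This imitates an iteration of Miller or Matet forcing. However, conditions are refined one coordinate at a time. As a result, isomorphic conditions can be amalgamated, which gives the ℵ₂-c.c. for every δ.

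The partition theorem uses coherent idempotent ultrafilters, an idea from [1, 8]. Unwanted characters are excluded by an isomorphism-of-names argument in the style of [3], which replaces the ultrapowers of [12].

## 2. The forcing

Until Section 8, assume the hypotheses of the Main Theorem. Fix a family of pairwise disjoint sets, called *sorts*, all disjoint from δ+1. For each κ ∈ S there are λ sorts of size κ, and there are no others. Let Λ be the union of δ and the sorts. The elements of δ are the *clocks*.

A *support* is a countable set a ⊆ Λ with 0 ∈ a and a∖δ ≠ ∅. Its set of *cuts* is C(a) = (a∩δ) ∪ {δ}. For γ ≤ δ, let γ|a be the least cut of a that is ≥ γ. Thus γ and γ|a have the same clocks of a below them.

### Gates

Gates will produce one ultrafilter for each sort. A *gate* on a consists of:

- a sort I meeting a, and an integer h ≥ 1, the *width*;
- nonempty finite alphabets $K_\alpha\subseteq\omega$ for α ∈ a∖δ, all singletons except for finitely many α, which lie in I;
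- a finite set R(x) ⊆ ω for each *letter* $x\in K=\prod_\alpha K_\alpha$.

We require that for all y ∈ ω and α ∈ a∖δ,

$$|\{x(\alpha):y\in R(x)\}|\le h.\tag{W}$$

A gate on a′ ⊇ a *refines* this gate if it has the same sort and width, $K'_\alpha\subseteq K_\alpha$ for α ∈ a∖δ, and R′(x) ⊆ R(x↾a) for all x.

Let ℓ₀, ℓ₁, … list the total computable functions. A *requirement* is a pair (b,m), where m ≥ 1 and b is a nonempty finite subset of a contained in one sort. A gate is *(b,m)-large* if:

- its sort contains b;
- any m of the sets R(x), repetitions allowed, have a common point;
- $|K_\alpha|\ge\ell_j(h)$ for all α ∈ b and j ≤ m.

**Lemma 2.1.** *For each (b,m) there is m\* with the following property. If a gate is (b,m\*)-large and its pairs (x,y) with y ∈ R(x) are 2-coloured, then it has a (b,m)-large refinement on the same support whose pairs all have one colour.*

*Proof.* Shrink the alphabets outside b to singletons. An *l-box* is a product of l-element subsets of the $K_\alpha$, α ∈ b. By the finite product Ramsey theorem, choose l ≥ m such that every 2-colouring of the points of an l-box is constant on an m-box.

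Call an m-box Q *c-good* if there is y such that for every x ∈ Q we have y ∈ R(x) and (x,y) has colour c. If $m^*\ge l^{|b|}$, every l-box contains an m-box that is c-good for some c.

Colour each m-box by the least c for which it is c-good, or by "bad" if there is none. By the product Ramsey theorem there is a homogeneous box K′ of side max(l, ℓ₀(h), …, ℓ_m(h)), provided the sizes of the alphabets exceed a certain computable function of h. This holds if m\* is large enough, independently of h. The colour c of K′ cannot be "bad".

For x ∈ K′, let R′(x) be the set of y ∈ R(x) such that (x,y) has colour c. Any m points of K′ lie in an m-box, so this gate is (b,m)-large. ∎

### Conditions

A *condition* p consists of the following data.

1. A support $a=a_p$ and natural numbers t₀ < t₁ < ⋯.
2. Finite sets {0,δ} ⊆ Π₀ ⊆ Π₁ ⊆ ⋯ with union C(a).
3. Gates Γ_i on a, for i < ω, with alphabets $K_{\alpha,i}$ and sets $R_i(x)\subseteq[t_i,t_{i+1})$. For every requirement (b,m), infinitely many Γ_i are (b,m)-large.
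4. An *output map* $o_\alpha$ for each α ∈ a. An *α-string* of length n is an element of 2ⁿ if α is a clock, and of $\prod_{i<n}K_{\alpha,i}$ otherwise. The map $o_\alpha$ sends α-strings of length n injectively into $\omega^{t_n}$ and preserves extension.

Output maps can always be chosen, since the t_i increase strictly and ω is infinite.

Conditions exist. Take a = {0,α} with α in a sort. Give Γ_i width h = i+1 and a sufficiently large alphabet $K_{\alpha,i}$. Let $[t_i,t_{i+1})$ index the h-element subsets of this alphabet, and let R_i(x) consist of those containing x(α). Then Γ_i is ({α},h)-large.

A *state* of p is a finite sequence $s=((\gamma_i,x_i))_{i<n}$ of *moves*, where x_i is a letter of Γ_i and γ_i ∈ F(s↾i). Here

$$F(s)=\Pi_0\cup\bigcup_{j<|s|}\bigl(\Pi_{j+1}\cap[0,\gamma_j]\bigr)$$

is the set of *available cuts*. So a move with cut γ makes further cuts below γ available. Since $F(s)\subseteq\Pi_{|s|}$, there are finitely many states of each length.

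A *top move* has cut δ. The *default move* has cut 0 and takes the least element of every alphabet.

For α ∈ a, the *row* $s_\alpha$ is the following α-string. If α is not a clock, $s_\alpha(i)=x_i(\alpha)$. If α is a clock, $s_\alpha(i)=1$ exactly when α < γ_i, and we then say that α *moves* at stage i. A state is determined by its rows.

### The order

We put q ≤ p if $a_p\subseteq a_q$ and there are numbers k₀ < k₁ < ⋯ and maps $\varphi_\alpha$, for $\alpha\in a_p$, as follows. We have $t^q_n=t^p_{k_n}$. The map $\varphi_\alpha$ sends α-strings of q of length n to α-strings of p of length k_n, preserves extension, and satisfies $o^q_\alpha=o^p_\alpha\circ\varphi_\alpha$. Writing $E_i=[k_i,k_{i+1})$, we further require:

- **(M1)** For every state s of q, the strings $\varphi_\alpha(s_\alpha)$ are the rows of a state φ(s) of p.
- **(M2)** For each i there is d_i ∈ E_i with two properties. First, $\gamma|a_p\in\Pi^p_{d_i+1}$ for all $\gamma\in\Pi^q_{i+1}$. Second, for every clock $\alpha\in a_p$ and every string u of length greater than i: if u(i) = 0 then $\varphi_\alpha(u)$ vanishes on E_i, and if u(i) = 1 then $\varphi_\alpha(u)(d_i)=1$.
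- **(M3)** If the sort of $\Gamma^q_i$ meets $a_p$, there is c_i ∈ E_i such that $\Gamma^q_i$ refines $\Gamma^p_{c_i}$, and $\varphi_\alpha(u)(c_i)=u(i)$ for all non-clocks $\alpha\in a_p$. At every position other than these c_i, the value of $\varphi_\alpha(u)$ for a non-clock α does not depend on u.

These properties hold for the identity and are preserved by composition. So we obtain a preorder ℙ.

Properties (M2) and (M3) imply that the $\varphi_\alpha$ are injective. When constructing an extension we therefore always define $t^q_n=t^p_{k_n}$ and $o^q_\alpha=o^p_\alpha\circ\varphi_\alpha$. Output maps on new coordinates are arbitrary unless specified.

For a state s of length n, define $p^s$ by deleting the first n stages. Its support is a, its times are $t_{n+i}$, and its gates are $\Gamma_{n+i}$. Its sets of cuts are $F(s),\Pi_{n+1},\Pi_{n+2},\dots$, and its output maps are $u\mapsto o_\alpha(s_\alpha{}^\frown u)$. Then $p^s\le p$, and q ≤ p implies $q^s\le p^{\varphi(s)}$.

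It follows that $\{p^s:|s|=n\}$ is predense below p. It is an antichain, because the output maps are injective. Hence a generic filter G containing p determines a branch $g_p$ through the states of p. If q ≤ p are in G, then $\varphi(g_q)=g_p$. By (M2) and density, $g_p$ has infinitely many top moves.

The real $o^G_\alpha=\bigcup_n o^p_\alpha((g_p{\restriction}n)_\alpha)$ does not depend on the choice of p ∈ G with $\alpha\in a_p$. Together with $o^p_\alpha$, it determines the α-row of $g_p$.

## 3. Amalgamation

An *embedding* of a support a is an injection ι: a → Λ such that:

- ι fixes 0 and maps clocks increasingly to clocks;
- ι maps non-clocks to non-clocks, and two of them share a sort exactly when their images do.

An embedding transports a condition p to a condition ιp, and it preserves ≤. We call p and p′ = ιp *twins* if ι fixes all common coordinates and maps each sort meeting both supports to itself.

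Among any ℵ₂ conditions there are ℵ₂ pairwise twins whose supports form a Δ-system. To see this, use CH to apply the Δ-system lemma to the supports and to the sets of sorts meeting them. There are only ℵ₁ isomorphism types over the resulting countable root.

**Lemma 3.1.** *Let p and p′ = ιp be twins with supports a and a′. Let ρ ≤ δ exceed all their common clocks, and let Z be a countable set of clocks. There is q ≤ p, p′ with support a ∪ a′ ∪ Z that forces the following. If β ∈ a and β′ ∈ a′ are clocks ≥ ρ, there are only finitely many stages at which both β moves in $g_p$ and β′ moves in $g_{p'}$.*

*Proof.* Choose increasing finite sets $\Pi^q_i$ exhausting $C(a_q)$, with $\Pi^q_0=\{0,\delta\}$. List the requirements for $a_q$ as (b_i,m_i), each infinitely often.

Choose l with $\rho|a\in\Pi^p_{l+1}$ and $\rho|a'\in\Pi^{p'}_{l+1}$, and put k₀ = l+1. In both p and p′, the image of the empty state has default letters, cut 0 before stage l, and cut δ at stage l.

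Recursively choose k_i ≤ d_i < d′_i < c_i and put $k_{i+1}=c_i+1$. Take d_i so large that $\gamma|a\in\Pi^p_{d_i}$ and $\gamma|a'\in\Pi^{p'}_{d_i}$ for all $\gamma\in\Pi^q_{i+1}$. To choose c_i, let I be the sort containing b_i.

- Suppose I meets only one of a and a′. Choose c_i so that the corresponding condition has a (b_i,m_i)-large gate there. Let $\Gamma^q_i$ be that gate, with default singleton alphabets on the remaining coordinates.
- Suppose I meets both. Put b = (b_i∩a) ∪ ι⁻¹[b_i∩a′], and choose c_i so that $\Gamma^p_{c_i}$ is (b,2m_i)-large. Keep the alphabets of both gates at c_i, and put
$$R^q_i(x)=R^p_{c_i}(x{\restriction}a)\cap R^{p'}_{c_i}(x{\restriction}a').$$
This is a (b_i,m_i)-large gate of the same width.

Now define the maps on E_i. A non-clock copies its i-th input at c_i and takes default values elsewhere. A clock with input 0 does not move. A clock α with input 1 moves

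- at d_i and d′_i, if α < ρ;
- only at d_i, if α ≥ ρ and α ∈ a;
- only at d′_i, if α ≥ ρ and α ∈ a′.

A common coordinate gets the same map, and hence the same output map, from both sides. Properties (M2) and (M3) hold, with d′_i as the witness in (M2) for p′.

For (M1), consider a move of q with cut γ. The condition p sees the cuts γ|a at d_i and min(γ,ρ)|a at d′_i. The condition p′ sees min(γ,ρ)|a′ at d_i and γ|a′ at d′_i. All other cuts in E_i are 0. By induction on s and the choice of d_i,

$$\{\eta|a:\eta\in F^q(s)\cup\{\rho\}\}\subseteq F^p(\varphi(s)),$$

and likewise for p′. So all these cuts are available.

After stage l, β moves only at stages d_i, and β′ moves only at stages d′_i. ∎

**Corollary 3.2.** *ℙ is ℵ₂-c.c. For each α ∈ Λ, the conditions with α in their support are dense.*

*Proof.* Twins are compatible, by the lemma with ρ = δ. To add a clock α, use p′ = p and Z = {α}. To add a new α in a sort I, amalgamate p with a twin containing α. If I meets $a_p$, obtain the twin by replacing one element of $a_p\cap I$ by α. Otherwise, move all the coordinates of one sort of p into I. ∎

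## 4. Fusion

Write $q\le_n p$ if q ≤ p and:

- k_i = i for i ≤ n, and $\varphi_\alpha(u)$ extends u whenever |u| ≤ n+1;
- $\Pi^q_i=\Pi^p_i$ for i ≤ n+1;
- for i ≤ n, the gate $\Gamma^q_i$ is $\Gamma^p_i$ with singleton alphabets on the new coordinates.

We then identify the states of p and q of length at most n+1. For such states, $q^s\le p^s$. The relation $\le_n$ is transitive.

**Lemma 4.1.** *Let D be dense open, and let s be a state of p of length n+1 ending with a top move. There is $q\le_n p$ with $q^s\in D$.*

*Proof.* Take $r\le p^s$ in D. Replacing r by $r^v$, where v ends with a sufficiently late top move, we may assume $\Pi^p_{n+1}\subseteq\Pi^r_0$. Let ψ witness r ≤ p, with stages d_i as in (M2). Note that ψ(∅) extends s.

The condition q has support $a_r$. Its gates are those of p at stages 0, …, n, followed by those of r. Its sets of cuts are

$$\Pi^p_0,\dots,\Pi^p_{n+1},\Pi^r_1,\Pi^r_2,\dots.$$

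Its times are $t^p_0,\dots,t^p_n,t^r_0,t^r_1,\dots$.

For $\alpha\in a_p$, let $\varphi_\alpha$ be the identity on strings of length at most n. For |u| = n+1, the string $\varphi_\alpha(u^\frown v)$ has the same length as $\psi_\alpha(v)$ and begins with u. Beyond stage n it is defined as follows.

- If α is not a clock, or if u(n) = 1, it agrees with $\psi_\alpha(v)$.
- If α is a clock and u(n) = 0, it has value v(i) at d_i and value 0 elsewhere.

Properties (M2) and (M3) are inherited from ψ.

To check (M1), let $u^\frown v$ now be a state of q, with |u| = n+1. Let γ\* be the last cut of u, and let γ_i be the cuts of v. Since $F^q(u)\subseteq\Pi^p_{n+1}\subseteq\Pi^r_0$, the sequence v is a state of r. Let η_k be the cuts of ψ(v). By (M2), $\eta_{d_i}=\gamma_i|a_p$. At a stage k > n, the rows we have defined correspond to the cut

$$\eta'_k=\begin{cases}\eta_k&\text{if $k$ is some $d_i$,}\\ \min(\eta_k,\gamma^*)&\text{otherwise.}\end{cases}$$

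We show that this cut is available at stage k.

- If η′_k = γ\*, it was already available at stage n.
- Suppose η′_k < γ\*, so η′_k = η_k. If $\eta_k\in\Pi^p_{n+1}$, the move at stage n makes it available. Otherwise, since ψ(v) is a state, there is j with n < j < k, $\eta_k\in\Pi^p_{j+1}$ and η_k ≤ η_j. Then η_k ≤ η′_j as well.
- Suppose η′_k > γ\*, so k = d_i and $\eta'_k=\gamma_i|a_p$. If $\gamma_i\in F^q(u)=F^p(u)$, we are done. Otherwise there is j < i with $\gamma_i\in\Pi^r_{j+1}$ and γ_i ≤ γ_j. By (M2), $\gamma_i|a_p\in\Pi^p_{d_j+1}$, and this cut is at most $\gamma_j|a_p=\eta'_{d_j}$.

For $\alpha\in a_r\setminus a_p$, choose an output map with $o^q_\alpha(s_\alpha{}^\frown v)=o^r_\alpha(v)$. The same equation holds for $\alpha\in a_p$, because s ends with a top move. Thus $q^s$ equals r, except that its first set of cuts may be smaller. So $q^s\le r$. ∎

**Lemma 4.2.** *Given p and dense open sets D_n, there is q ≤ p such that $q^s\in D_n$ whenever s has length n+1 and ends with a top move. Moreover, ℙ is proper.*

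*Proof.* First note that we can *skip* stages. Given r and k > n, fill the stages strictly between n and k with default moves. Let the new stage n+1+i be the old stage k+i. Keep $\Pi_0,\dots,\Pi_{n+1}$, and let the new $\Pi_{n+2+i}$ be the old $\Pi_{k+1+i}$. The result is a $\le_n$-extension of r. By choosing k suitably, we can make its gate at stage n+1 large for a given requirement, and put a given cut into its $\Pi_{n+2}$.

Put p₀ = p. Obtain $p_{n+1}\le_n p_n$ by applying Lemma 4.1 with D_n to each state of length n+1 ending with a top move, and then skipping. Use bookkeeping so that every cut and every requirement of $\bigcup_n a_{p_n}$ is treated infinitely often.

Each time, set of cuts, gate and output value eventually stabilizes, apart from the addition of singleton alphabets. The bookkeeping ensures that the limit q is a condition.

For fixed m, the maps witnessing $p_l\le p_m$ stabilize on strings of each length as l → ∞. Each instance of (M1)–(M3) involves only finitely many stages, so the limit maps witness $q\le p_m$. They also give $q^s\le p_{n+1}^s$ for |s| = n+1. This proves the first assertion.

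For properness, let M be a countable elementary submodel containing ℙ and p. Let D_n be the intersection of the first n+1 dense open sets in an enumeration of those in M. Carry out the construction with every p_n in M. Then q forces that, for infinitely many n, the condition $p_{n+1}^{g_q\restriction(n+1)}$ lies in G ∩ D_n ∩ M. So q is M-generic. ∎

Say that p *reads* a name ż for an element of $\omega^\omega$ if $p^s$ decides ż↾(n+1) whenever s has length n+1 and ends with a top move. The *reading* is the function assigning these values to these states. By Lemma 4.2 and (M2), the conditions reading ż form a dense open set.

Since $|\mathbb P|=\lambda^{\aleph_0}=\lambda$, and each condition has at most ℵ₁ readings, ℙ forces 𝔠 ≤ λ.

## 5. The partition theorem

For p ∈ G and a sort I meeting $a_p$, write $g_p=((\gamma_i,x_i))_i$ and define

$$D_p=\{t^p_i:i<\omega\},\qquad B^I_p=\bigcup\{R^p_i(x_i):\Gamma^p_i\text{ has sort }I\}.$$

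We identify subsets of ω with their characteristic functions.

**Theorem 5.1.** *Let Ȧ name a subset of ω, and let p be a condition.*

1. *Some q ≤ p forces that Ȧ is constant on $D_q$.*
2. *For each sort I meeting $a_p$, some q ≤ p forces that Ȧ is constant on $B^I_q$.*

We first associate ultrafilters with a condition, then describe a general way to refine it, and finally apply that construction twice.

### Idempotents

Fix p with support a. A *word* is a nonempty finite partial function w on ω such that each w(k) is a pair consisting of a cut of a and a letter of Γ_k. If the domain of u lies entirely below that of v, put uv = u ∪ v.

Let ŵ be the sequence of length max dom(w)+1 obtained by filling the gaps of w with default moves. Call w *legal* if ŵ is a state.

Consider the ultrafilters on words that contain, for each k, the set of words starting after k. They form a compact semigroup under

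$$A\in\mathbf u\mathbf v\iff\{u:\{v:uv\in A\}\in\mathbf v\}\in\mathbf u ,$$

and $\mathbf u\mapsto\mathbf{uv}$ is continuous. For a word w, let $w\mathbf u$ be the image of $\mathbf u$ under v ↦ wv.

We use two standard facts about a nonempty closed subsemigroup T [9, Chapters 1 and 2]. It contains an idempotent. Moreover, it contains a *minimal* idempotent $\mathbf e$, and then $\mathbf eT\mathbf e$ is a group with identity $\mathbf e$.

For η ∈ C(a), let $\pi_\eta$ replace each cut γ in a word by min(γ,η). It induces a continuous homomorphism of our semigroup.

For γ ∈ C(a), let $L_\gamma$ be the set of words w such that:

- the first cut of w is γ, and $\gamma\in\Pi_{\min\operatorname{dom}w}$;
- for each later cut η of w, there is an earlier j ∈ dom(w) whose cut is at least η and with $\eta\in\Pi_{j+1}$.

Thus L₀ consists of the words whose cuts are all 0. The following facts are immediate from the definitions.

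- **(L1)** Words in $L_\delta$ are legal. If w is legal, γ ∈ F(ŵ), and $v\in L_\gamma$ starts after w, then wv is legal.
- **(L2)** Let η ≤ γ, and let $u\in L_\gamma$ start at a stage k with η ∈ Π_k. Then $\pi_\eta(u)\in L_\eta$, and $uv\in L_\gamma$ for every $v\in L_\eta$ starting after u.

In particular, the ultrafilters containing $L_\gamma$ form a nonempty closed subsemigroup $L_\gamma^*$.

**Lemma 5.2.** *There are idempotents $\mathbf e_\gamma\in L^*_\gamma$, for γ ∈ C(a), such that $\mathbf e_0$ is minimal in $L_0^*$ and*

$$\pi_\eta(\mathbf e_\gamma)=\mathbf e_\eta,\qquad \mathbf e_\gamma\mathbf e_\eta=\mathbf e_\gamma\qquad(\eta\le\gamma).$$

*Proof.* Choose $\mathbf e_0$ minimal and recurse on the well-ordered set C(a). For η < γ put

$$T_\eta=\{\mathbf u\in L_\gamma^*:\pi_\eta(\mathbf u)=\mathbf e_\eta,\ \mathbf u\mathbf e_\eta=\mathbf u\}.$$

Each $T_\eta$ is closed, both topologically and under multiplication. By the induction hypothesis these sets decrease as η increases.

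They are also nonempty. Let $\mathbf v$ be the image of $\mathbf e_\eta$ under the map that raises the first cut of a word to γ. Then $\mathbf v\in L_\gamma^*$ and $\pi_\eta(\mathbf v)=\mathbf e_\eta$, so $\mathbf v\mathbf e_\eta\in T_\eta$ by (L2).

By compactness, $\bigcap_{\eta<\gamma}T_\eta$ is a nonempty closed subsemigroup. Let $\mathbf e_\gamma$ be an idempotent in it. ∎

For a sort I meeting a, consider the triples τ = (k,x,y) such that Γ_k has sort I and y ∈ R_k(x). Call a set of triples *rich* if, for every requirement (b,m) with b ⊆ I, there are infinitely many k for which it contains all the triples of some (b,m)-large refinement of Γ_k on a.

By Lemma 2.1, the sets that are not rich form a proper ideal. Fix an ultrafilter $\mathbf y_I$ consisting of rich sets.

Let $\bar\tau$ be the word {k ↦ (0,x)}, and let $\bar{\mathbf y}_I\in L_0^*$ be the image of $\mathbf y_I$ under $\tau\mapsto\bar\tau$. Let $\mathbf z_I$ be the inverse of $\mathbf e_0\bar{\mathbf y}_I\mathbf e_0$ in the group $\mathbf e_0L_0^*\mathbf e_0$. Since $\mathbf e_\gamma=\mathbf e_\gamma\mathbf e_0$ and $\mathbf z_I=\mathbf e_0\mathbf z_I$, we have

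$$\mathbf e_\gamma\bar{\mathbf y}_I\mathbf z_I=\mathbf e_\gamma\qquad\text{for all }\gamma\in C(a).\tag{0}$$

### The block construction

We build q ≤ p with the same support and the same sets Π_n. To each state s of q we assign a legal word $w_s$, and we will have $\varphi(s)=\hat w_s$. We maintain

$$|\hat w_s|=k_{|s|}\ge |s|,\qquad F^q(s)\subseteq F^p(\hat w_s).$$

Start with any legal word $w_\emptyset$, and list the requirements, each infinitely often.

At stage n, let (b,m) be the n-th requirement and let I be its sort. Write Π_n = {η₀ < ⋯ < η_l}. A *candidate* is a tuple (v₀, …, v_l, τ, z), where $v_j\in L_\delta$, τ is a triple of sort I, and z ∈ L₀. The words $v_0,\dots,v_l,\bar\tau,z$ must come in this order, starting at or after k_n. "Almost all candidates" refers to the iterated quantifier

$$\forall^{\mathbf e_\delta}v_0\cdots\forall^{\mathbf e_\delta}v_l\ \forall^{\mathbf y_I}\tau\ \forall^{\mathbf z_I}z.$$

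For a state s of q of length n and $\gamma\in F^q(s)$, put

$$\zeta_j=\max\bigl(F^q(s)\cap[0,\min(\eta_j,\gamma)]\bigr),$$

$$u(s,\gamma)=w_s\,\pi_{\zeta_0}(v_0)\cdots\pi_{\zeta_l}(v_l),\qquad w(s,\gamma)=u(s,\gamma)\,\bar\tau\,z .$$

So one move of q with cut γ runs through all the available cuts up to γ, in increasing order. Define also

$$\mathbf T(s,\gamma)=w_s\prod_{\eta\in F^q(s),\ \eta\le\gamma}\mathbf e_\eta ,$$

with the product taken in increasing order.

**Claim.** *For any set A of words, almost all candidates satisfy the following for all these s and γ:*

$$u(s,\gamma)\in A\iff A\in\mathbf T(s,\gamma)\iff w(s,\gamma)\in A.\tag{1}$$

*Moreover, with $F'=F^q(s)\cup(\Pi_{n+1}\cap[0,\gamma])$, for all γ′ ∈ F′,*

$$A\in w(s,\gamma)\prod_{\eta\in F',\ \eta\le\gamma'}\mathbf e_\eta\iff A\in\mathbf T(s,\max(\gamma,\gamma')).\tag{2}$$

*Proof.* The ζ_j list $F^q(s)\cap[0,\gamma]$ in nondecreasing order, possibly with repetitions. By Lemma 5.2 and idempotence, the image of the iterated quantifier under u(s,γ) is $\mathbf T(s,\gamma)$. By (0), the same is true for w(s,γ). This gives (1).

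The product $\mathbf T(s,\gamma)$ ends in $\mathbf e_\gamma$, which absorbs on its right every $\mathbf e_\eta$ with η ≤ γ. Also, F′ agrees with $F^q(s)$ above γ. Hence

$$\mathbf T(s,\gamma)\prod_{\eta\in F',\ \eta\le\gamma'}\mathbf e_\eta=\mathbf T(s,\max(\gamma,\gamma')).$$

This gives (2), by the definition of the product. ∎

Suppose we are given finitely many properties, each true of almost all candidates. We can choose v₀, …, v_l successively, then a (b,m)-large refinement Γ′ of a later gate Γ_k, and then a single z, so that the properties hold for *every* triple τ of Γ′. Here we use that members of $\mathbf y_I$ are rich and that Γ′ has finitely many triples.

Put $\Gamma^q_n=\Gamma'$. Let $w_{s^\frown(\gamma,x)}$ be w(s,γ), computed with the letter x at stage k. These words are legal by (L1) and (L2), and they all have the same domain. Since ζ_l = γ, the inclusion between the sets of available cuts is maintained.

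It remains to check that $s\mapsto\hat w_s$ is given by maps $\varphi_\alpha$ acting on single rows. For a non-clock this is clear, and (M3) holds with c_n = k.

Let α be a clock and let |s| = n. Let j\* be one more than the last stage at which α moves in s, or 0 if there is no such stage. Let ν be the least element of $\Pi_{j^*}$ above α. Then ν is the least element of $F^q(s)$ above α. Indeed, every element of $F^q(s)$ above α lies in $\Pi_{j^*}$. Conversely ν is available: this is clear if j\* = 0, and otherwise ν is at most the cut played at stage j\*−1.

Consequently, α < ζ_j exactly when α < γ and ν ≤ η_j. So the α-row on $[k_n,k_{n+1})$ obeys the following rule. On input 0 it vanishes. On input 1 it copies the α-rows of those v_j with η_j ≥ ν, and vanishes elsewhere.

The value ν depends only on the earlier inputs of α, so this rule defines $\varphi_\alpha$ on all strings. Property (M2) holds with d_n = min dom(v_l). Thus q ≤ p.

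### Proof of Theorem 5.1

**Step 1: removing dependence on the future.** We may assume that p reads Ȧ. We find q ≤ p such that

$$q^s\text{ decides }\dot A{\restriction}[0,t^q_{|s|}]\text{ for every state }s.\tag{3}$$

Let $A^c_y$ be the set of legal words w with $p^{\hat w}\Vdash\dot A(y)=c$. Run the block construction, requiring (1) and (2) at stage n for all $A_y^c$ with $y\le t^q_n$ and c < 2.

Let |s| = n and $y\le t^q_n$. The ultrafilter $\mathbf T(s,\delta)$ concentrates on legal words with a top move after stage y. So it contains $A^c_y$ for some c. By (2), $A^c_y\in\mathbf T(s',\delta)$ for every s′ ⊇ s. By (1), every proper extension of s that ends with a top move forces Ȧ(y) = c. Since $g_q$ has infinitely many top moves, $q^s$ forces Ȧ(y) = c. This proves (3).

**Step 2: removing dependence on the past.** Now assume that p itself satisfies (3), and form the words and ultrafilters for this p.

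For part 1 of the theorem, give a legal word w the colour c if $p^{\hat w}\Vdash\dot A(t_{|\hat w|})=c$. For part 2, give it the colour c if, for $\mathbf y_I$-almost all τ = (k,x,y), the state determined by $w\bar\tau$ forces Ȧ(y) = c. In either case, (3) gives each legal word exactly one colour. Let A be the colour class belonging to $\mathbf e_\delta$, and let c be its colour.

Since $\mathbf e_\delta$ absorbs every $\mathbf e_\eta$ on its right, we can choose $w_\emptyset\in A$ with $A\in\mathbf T(\emptyset,\gamma)$ for all γ ∈ Π₀. Run the block construction, requiring (1) and (2) for A. By induction, $A\in\mathbf T(s,\gamma)$ and $w_s\in A$ for all s and all $\gamma\in F^q(s)$.

In part 1, this says that q forces $\dot A(t^q_n)=c$ for all n.

In part 2, consider a stage of sort I. Almost all candidates have u(s,γ) ∈ A. By the definition of A, for almost all candidates the state determined by $u(s,\gamma)\bar\tau$ forces Ȧ(y) = c, where τ = (k,x,y). Require this as well, for all s and γ. Then q forces Ȧ to have value c on $B^I_q$. ∎

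## 6. The extension

If q ≤ p are in G, then $D_q\subseteq D_p$, and $B^I_q\subseteq B^I_p$ by (M3). All these sets are infinite, and passing to $p^s$ removes their elements below $t_{|s|}$. By Theorem 5.1, the sets $D_p$ form a base of an ultrafilter W, and the sets $B^I_p$ form a base of an ultrafilter $U_I$.

The sets $D_p$ lie in V, so χ(W) = ℵ₁ and 𝔲 = ℵ₁.

**Lemma 6.1.** *$\chi(U_I)=|I|$. Hence S ⊆ Sp and 𝔠 = λ.*

*Proof.* The set $B^I_p$ is computed from $(o^G_\alpha)_{\alpha\in I}$ using a ground-model enumeration of $a_p\cap I$ and a ground-model real. In V there are $|I|^{\aleph_0}=|I|$ such parameters. So $\chi(U_I)\le|I|$.

Suppose fewer than |I| of the sets $B_r^I$ form a base. Choose α ∈ I outside the supports of the corresponding conditions r, and choose p ∈ G with $\alpha\in a_p$. Then there are r and q ≤ p, r such that $\alpha\notin a_r$ and $q\Vdash B^I_r\subseteq B^I_p$.

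By largeness, some gate $\Gamma^q_i$ of sort I has $|K^q_{\alpha,i}|$ greater than its width, and has a letter x with some $y\in R^q_i(x)$. Fix a state s of q of length i. Let x′ be any letter agreeing with x off α, and put $s'=s^\frown(0,x')$.

Since $\alpha\notin a_r$, property (M3) shows that $q^{s'}$ forces $y\in B^I_r$. So it forces $y\in B^I_p$. Let c_i be as in (M3) for q ≤ p. Then y lies in $[t^p_{c_i},t^p_{c_i+1})$, so we must have $y\in R^p_{c_i}(x'{\restriction}a_p)$. This holds for every value of x′(α), contradicting (W). ∎

**Lemma 6.2.** *𝔡 = δ.*

*Proof.* By Lemmas 4.2 and 3.1, each $z\in\omega^\omega$ is read by some p ∈ G that has a largest clock β. The top moves of p are exactly the moves of β. Let H(i) bound all the values read by states of length i+1. Then z(n) ≤ H(i), where i is the first stage ≥ n at which β moves in $g_p$. This bound is computed from $o^G_\beta$ and a ground-model real. So 𝔡 ≤ δ.

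Conversely, any family of fewer than δ functions is read by conditions in G whose clocks all lie below one β < δ. Take p ∈ G with $\beta\in a_p$. Let z\*(n) be the least $t^p_i\ge n$ such that β moves at stage i of $g_p$.

Suppose r reads ż, all clocks of r are below β, and some q ≤ p, r forces z\*(n) ≤ ż(n) for all n ≥ n₀. Take a state s of q with $\beta\in F^q(s)$ and $n:=t^q_{|s|}\ge n_0$. Extend s by many moves with cut β. By (M2), each of them yields a top move in r, and none moves β in p. A long enough extension therefore decides ż(n) and forces z\*(n) to be larger. This contradiction shows that the family is not dominating. ∎

**Lemma 6.3.** *If δ ≥ ℵ₂, every ultrafilter in V[G] is nearly coherent with W. Hence NCF holds.*

*Proof.* Suppose p forces that U̇ is an ultrafilter not nearly coherent with W. For each β < δ choose $r_\beta\le p$ with β in its support. Below $r_\beta$ define

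$$f_\beta(n)=\bigl|\{k:t^{r_\beta}_{k+1}\le n\text{ and $\beta$ moves at stage $k$ of }g_{r_\beta}\}\bigr|.$$

This function is nondecreasing and unbounded, hence finite-to-one. Since $f_\beta(\dot U)\ne f_\beta(W)$ is forced, there is $p_\beta\le r_\beta$ forcing

$$f_\beta^{-1}\bigl[f_\beta[D_{p_\beta}]\bigr]\notin\dot U.$$

Let t_i be the times of $p_\beta$. If β does not move at stage i of $g_{p_\beta}$, then by (M2) $f_\beta$ is constant on $[t_i,t_{i+1})$. That interval is then contained in the displayed set. So $p_\beta$ forces

$$Y_\beta:=\bigcup\{[t_i,t_{i+1}):\beta\text{ moves at stage $i$ of }g_{p_\beta}\}\in\dot U.$$

Choose an ω₂-sequence of ordinals β < δ, each above all the clocks of the conditions $p_{\beta'}$ belonging to earlier terms β′. This is possible because δ ≥ ℵ₂ is regular. Thin the sequence so that the $p_\beta$ are pairwise twins and their supports form a Δ-system.

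Take three terms β₀ < β < β′. The common clocks of $p_\beta$ and $p_{\beta'}$ belong to $p_{\beta_0}$, so they are below β. Apply Lemma 3.1 with ρ = β. Twins have the same times, so the resulting common extension forces $Y_\beta\cap Y_{\beta'}$ to be finite. It also forces both sets into U̇, a contradiction. ∎

## 7. There are no other characters

**Lemma 7.1.** *ℙ forces Sp ⊆ S.*

*Proof.* Suppose p forces that U̇ has character κ ∉ S, with base $\{\dot B_\xi:\xi<\kappa\}$. Then cf κ > ω and δ < κ < λ.

For each ξ fix a maximal antichain $\mathcal A_\xi$ of conditions reading $\dot B_\xi$. Let X be the union of the supports of all these conditions. By the ℵ₂-c.c., |X| ≤ κ.

*A small model.* There is an elementary submodel N of a large H(θ), containing all these objects, such that:

- |N| < κ, $N^\omega\subseteq N$ and δ ⊆ N;
- every sort in N of size less than κ is a subset of N.

To see this, put μ = sup(S∩κ), so μ ≥ δ. If μ < κ, then (S2) implies cf μ > ω, and so $\mu^{\aleph_0}=\mu$. In this case close off in ω₁ steps with models of size μ. If μ = κ, then κ is regular by (S3), hence inaccessible. In this case close off in ω₁ steps with models of size less than κ.

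We show that p forces every subset of ω to be constant on some $B_\xi$ with ξ ∈ N. These sets then form a base of size less than κ, a contradiction. So let q ≤ p read a name Ȧ.

*Moving Ȧ away from X.* Choose an embedding ι of $a_q$ such that:

- ι fixes $a_q\cap N$ and maps each sort belonging to N to itself;
- ι maps the other sorts to sorts that are not in N and do not meet X;
- ι maps $a_q\setminus N$ outside X ∪ N.

This is possible for three reasons. All clocks lie in N. There are λ > κ sorts. And a sort in N that is not a subset of N has size greater than κ, because κ ∉ S.

Put q′ = ιq. Since $a_p\subseteq N$, we have q′ ≤ p. Let Ȧ′ be the name obtained by applying the transported reading of Ȧ to $g_{q'}$. Since U̇ is forced to be an ultrafilter, there are ξ < κ, $r\in\mathcal A_\xi$, c < 2 and q″ ≤ q′, r such that

$$q''\Vdash\dot A'\text{ has constant value $c$ on }\dot B_\xi.\tag{4}$$

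*Reflecting r into N.* Let 𝒥 be the set of sorts in N that meet $a_{q''}$. Both 𝒥 and $a_{q''}\cap N$ are countable, so they belong to N. By elementarity there are ξ\* ∈ N, $r^*\in\mathcal A_{\xi^*}\cap N$ and an embedding j with jr = r\*, such that:

- j carries the reading of $\dot B_\xi$ to the reading of $\dot B_{\xi^*}$;
- j fixes $a_r\cap N$ and the sorts of r that belong to N;
- j maps the other coordinates outside $a_{q''}\cap N$, and the other sorts outside 𝒥.

Indeed, once $a_r$ is enumerated, the isomorphism type of r with its reading is coded by a real. The demands on ξ\*, r\* and an enumeration of $a_{r^*}$ involve only this real and countably many elements of N. They are met by ξ and r themselves.

*Moving back.* Consider three maps: the identity on $a_{q''}\cap N$, the map j on $a_r$, and ι⁻¹ on $a_{q'}$. They agree where their domains overlap, since $a_r\cap a_{q'}\subseteq N$.

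Their union is injective, because $a_r\setminus N$ goes into $N\setminus a_{q''}$, while $a_{q'}\setminus N$ goes outside N. The same reasoning applies to sorts, since no sort outside N meets both $a_r$ and $a_{q'}$. Sorts are uncountable and there are uncountably many of them, so the union extends to an embedding ϑ of $a_{q''}$. Then ϑq″ ≤ q and ϑq″ ≤ r\*.

Statement (4) is equivalent to a combinatorial one: there are no y and no state of q″ whose image in r reads $y\in\dot B_\xi$ and whose image in q′ reads Ȧ′(y) ≠ c. This statement is preserved by ϑ. So ϑq″ forces Ȧ to have constant value c on $\dot B_{\xi^*}$, as required. ∎

Corollary 3.2 and Lemmas 4.2, 6.1–6.3 and 7.1 prove the Main Theorem. ∎

## 8. Restrictions on the spectrum

We now work in ZFC. The sum $\sum_UU_n$ consists of the sets A ⊆ ω×ω whose section $A_n$ lies in $U_n$ for U-almost all n. We write U⊗U′ when every $U_n$ equals U′.

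**Lemma 8.1.** *If U and all the $U_n$ have character at most ν, then*

$$\chi\Bigl(\sum\nolimits_UU_n\Bigr)\le\mathfrak d\cdot\operatorname{cf}([\nu]^{\aleph_0},\subseteq).$$

*If in addition the characters $\chi(U_n)$ increase strictly to ν, the character of the sum exceeds ν.*

*Proof.* Let $\{B_{n,\xi}:\xi<\nu\}$ be a base of $U_n$. Consider the sets

$$\bigcup_{n\in B}\Bigl(\{n\}\times\bigcap_{j\le f(n)}B_{n,\xi_j}\Bigr).$$

Here B ranges over a base of U, and f over an everywhere dominating family. The set {ξ_j : j < ω} ranges over a cofinal subfamily of $[\nu]^{\aleph_0}$, with one fixed enumeration for each member. These sets form a base of the sum.

For the second assertion, let $A^\xi$, ξ < ν, be members of the sum. For n ≥ 1 choose $C_n\in U_n$ that contains no section $A^\xi_n\in U_n$ with $\xi<\chi(U_{n-1})$. Then $\bigcup_{n\ge1}\{n\}\times C_n$ belongs to the sum and contains no $A^\xi$. ∎

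**Proof of Corollary B.** Assume 1. Then ℵ₁ = 𝔲 ∈ C. Let ν be a limit point of C of cofinality ω. By properness and GCH in V, the extension satisfies $\operatorname{cf}([\nu]^{\aleph_0})\le\nu^+$. Lemma 8.1 then gives an ultrafilter of character exactly ν⁺.

Assume 2. Add to C its singular limit points of uncountable cofinality. If the resulting set has no maximum, then sup C is inaccessible; in that case add also the singular cardinal $(\sup C)^{+\omega_1}$. We obtain an admissible set S with S ∩ Reg = C. Apply the Main Theorem with δ = ℵ₁. ∎

**Proof of Theorem C.** Suppose Sp ∩ Reg = {ℵ_m : 1 ≤ m < ω}, and choose $U_m$ of character ℵ_m.

We first show that 𝔡 < ℵ_ω. If 𝔡 > ℵ₁ = χ(U₁), then 𝔡 is the cofinality of $\omega^\omega/U_1$ [7, Proposition 1.1], so it is regular. The ultrafilter U₁⊗U₁ is not a P-point, so its character is at least 𝔡 [7, Proposition 1.6]. By Lemma 8.1 its character is exactly 𝔡. Hence 𝔡 ∈ Sp ∩ Reg, and so 𝔡 < ℵ_ω.

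Put $V_n=U_1\otimes\cdots\otimes U_n$ for n ≥ 1, and $V_\infty=\sum_{U_1}V_n$. By Lemma 8.1, each $\chi(V_n)$ is less than ℵ_ω, and

$$\chi(V_\infty)\le\mu:=\operatorname{cf}([\aleph_\omega]^{\aleph_0}).$$

By Shelah's pcf theory [14], μ is regular, exceeds ℵ_ω, and equals the cofinality of $\prod_{m\ge1}\omega_m$ under the pointwise order. It therefore suffices to show $\chi(V_\infty)\ge\mu$.

Let $\{B_{m,\xi}:\xi<\omega_m\}$ be a base of $U_m$. Choose $X_{m,\xi}\in U_m$ containing no $B_{m,\zeta}$ with ζ < ξ. For $A\in V_\infty$ and m ≥ 1, pick n ≥ m with $A_n\in V_n$. Then pick $h_A(m)$ so that $B_{m,h_A(m)}$ is contained in the m-th projection of $A_n$.

For $f\in\prod_m\omega_m$, the set

$$\bigcup_{n\ge1}\Bigl(\{n\}\times\prod_{1\le m\le n}X_{m,f(m)}\Bigr)$$

belongs to $V_\infty$. Any $A\in V_\infty$ contained in it satisfies $h_A\ge f$. So a base of $V_\infty$ yields a cofinal subset of $\prod_m\omega_m$. Thus μ ∈ Sp ∩ Reg, a contradiction. ∎
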